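\documentclass[12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathbf e}
\renewcommand{\a}{\mathbf a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Boundary layers without uniform convexity]{Sharp rates for boundary layers in periodic homogenization without uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of homogenization of the oscillating Dirichlet problem for periodic elliptic systems in domains which need not be uniformly convex. In every $C^{1,1}$ domain, the error is controlled by the corresponding error for the Laplacian. If the domain is convex or of finite type, the $q$-th power of the $L^q$ error, $q>2$, is given by the volume of an explicit boundary layer. In domains of type $k\ge3$, the optimal $L^2$ rate is $\ep^{1/k}|\log\ep|^{1/2}$, and it persists for measurable symmetric coefficients.
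\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement of results}

This paper concerns the behavior, as $\ep\to0$, of the solution $u^\ep:\Omega\to\R^L$ of
\begin{equation}\label{e.DP}
\left\{\begin{aligned}
&-\nabla\cdot\big(\a(x/\ep)\nabla u^\ep\big)=0&&\text{in }\Omega,\\
&u^\ep=g(x,x/\ep)&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
Throughout, $d\ge2$ and $\Omega\subseteq\R^d$ is a bounded $C^{1,1}$ domain. The tensor $\a$ is measurable and $\Z^d$-periodic, and for some $\lambda\in(0,1)$,
\[
p\cdot\a(y)p\ge\lambda|p|^2,\qquad|\a(y)p|\le\lambda^{-1}|p|\qquad\forall p\in\R^{d\times L}.
\]
The datum $g$ belongs to $C^{0,1}(\R^d;C^{0,1}(\T^d;\R^L))$. By linearity we may also use complex data. One wants to compare $u^\ep$ with the solution of
\begin{equation}\label{e.hom}
-\nabla\cdot(\bar\a\nabla\bar u)=0\ \text{ in }\Omega,\qquad\bar u=\bar g\ \text{ on }\partial\Omega,
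\end{equation}
where $\bar\a$ is the homogenized tensor and $\bar g$ is a homogenized boundary condition.

Most of what is known concerns smooth $\a$ and $g$ and smooth, uniformly convex domains. In that setting, G\'erard-Varet and Masmoudi~\cite{GVM} constructed $\bar g$ and obtained an algebraic rate. Armstrong, Kuusi, Mourrat and Prange~\cite[Theorem 1]{AKMP} proved that, for $q\in[2,\infty)$ and $\delta>0$,
\begin{equation}\label{e.old}
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\le C\ep^{\kappa-\delta},
\end{equation}
with $\kappa=\min\{\frac{d-1}3,1\}$. Shen and Zhuge~\cite{SZ1} reached $\kappa=\min\{\frac{d-1}2,1\}$, the exponent found for constant coefficients in~\cite{ASS}.

Much less is known when the curvature degenerates. Aleksanyan~\cite{Al} showed that convergence can be arbitrarily slow in a convex domain. We say that $\Omega$ is \emph{of type $k$} if $\partial\Omega$ is locally the graph of a $C^{k+1}$ function $\varphi$ with $\sum_{l=2}^k|\nabla^l\varphi|>0$, and \emph{of finite type} if this holds for some $k$. All bounded analytic domains are of finite type. For smooth domains of type $k$, Zhuge~\cite{Z2} proved~\eqref{e.old} with an explicit $\kappa<\frac1{k-1}$, equal to $\frac14$ when $d=2$ and $k=3$. He obtained the exponent $\frac1k$ for constant coefficients, and asked for the optimal rate.

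We find the rate domain by domain. For $\zeta\in\R^d$, let $E_\zeta$ be the harmonic function in $\Omega$ with boundary values $\exp(2\pi i\zeta\cdot x)$. Define
\[
r_\zeta(x):=\sup\Big\{r\in(0,1]:\ \mathop{\osc}_{x'\in B_r(x)\cap\partial\Omega}\zeta\cdot x'\le1\Big\},\qquad V(\zeta):=\int_{\partial\Omega}r_\zeta .
\]
Thus $r_\zeta$ is the local wavelength, along $\partial\Omega$, of the plane wave with frequency $\zeta$. It is also the depth to which this wave penetrates, so $V(\zeta)$ measures the volume of its boundary layer.

\begin{theorem}\label{t.1}
Assume that $\a$ and $g$ are smooth. There exists $\bar g$, H\"older continuous of every order less than one, such that the following hold for $q\in[2,\infty)$, $N\ge0$ and $\ep\in(0,\frac12]$, with $C=C(q,N,\a,g,\Omega)$.
\begin{enumerate}
\item[(i)] With no further assumption on $\Omega$,
\[
\|u^\ep-\bar u\|_{L^q(\Omega)}\le C\sup_{\xi\in\Z^d\setminus\{0\}}|\xi|^{-N}\|E_{\xi/\ep}\|_{L^q(\Omega)}.
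\]
\item[(ii)] If $\Omega$ is convex or of finite type, then
\[
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\le C\sup_{\xi\in\Z^d\setminus\{0\}}|\xi|^{-N}V(\xi/\ep)\cdot
\begin{cases}|\log\ep|&\text{if }q=2,\\1&\text{if }q>2.\end{cases}
\]
\item[(iii)] If $\Omega$ is convex or of finite type, there are an integer $m(\a,\Omega)\ge1$ and $c(q,\a,\Omega)>0$ with the following property. For every $\xi\in\Z^d\setminus\{0\}$ and unit vector $b\in\R^L$, the datum $g=\exp(2\pi im\xi\cdot y)\,b$ gives
\[
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\ge c\,V(\xi/\ep).
\]
\end{enumerate}
\end{theorem}

For the Laplacian and $g=\exp(2\pi i\xi\cdot y)$, we have $u^\ep-\bar u=E_{\xi/\ep}$. Part~(i) therefore says that the oscillations of the coefficients cost nothing. By~(iii), the estimate~(ii) is sharp when $q>2$ for every admissible domain and every smooth $\a$. Here is an example, in which $n$ is the outer unit normal.

\begin{corollary}\label{c.convex}
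Let $\a$ and $g$ be smooth. Assume that $\Omega$ is convex and that, for some real $k\ge2$, we have $(x-x')\cdot n(x)\ge c|x-x'|^k$ for all $x,x'\in\partial\Omega$. Then, for $q\in(2,\infty)$,
\[
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\le C\cdot
\begin{cases}\ep&\text{if }k<d,\\ \ep|\log\ep|&\text{if }k=d,\\ \ep^{d/k}&\text{if }k>d.\end{cases}
\]
If $k=2$, this also holds for $q=2$.
\end{corollary}

Uniformly convex domains are the case $k=2$. Our second theorem answers Zhuge's question, and it does not need smooth coefficients.

\begin{theorem}\label{t.2}
Let $\Omega$ be of type $k\ge3$ and $q\in[1,\infty)$. Assume either that $\a$ is continuous, or that $\a=\a^*$ and $(d-2)q\le2d$. There exist $\bar g$, independent of $q$ and H\"older continuous of every order less than one, and $C(q,\a,g,\Omega)$ such that, for $\ep\in(0,\frac12]$,
\begin{equation}\label{e.typek}
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\le C\cdot
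\begin{cases}\ep^{q/k}&\text{if }q<2,\\ \ep^{2/k}|\log\ep|&\text{if }q=2,\\ \ep^{2/k}&\text{if }q>2.\end{cases}
\end{equation}
For every $d\ge2$ and $k\ge3$, all three rates are attained by the Laplacian in a smooth domain of type $k$.
\end{theorem}

The exponent $\frac2k$ is twice the one obtained in~\cite{Z2} for constant coefficients. Theorem~\ref{t.2} shows that the logarithm in Theorem~\ref{t.1}(ii) is needed in some domains, and Corollary~\ref{c.convex} shows that it is not needed in others. We do not classify these two cases, and we do not treat coefficients which are both discontinuous and nonsymmetric. For smooth coefficients, the H\"older continuity of $\bar g$ is known from~\cite{SZ2,FZ}.

As in~\cite{AKMP}, the proof starts by transferring the oscillations of $\a$ to the boundary condition, using Dirichlet correctors in the manner of Kenig, Lin and Shen~\cite{KLS}. (A related approximation is studied numerically in~\cite{Mo}.) We find that $u^\ep$ is close to the solution of the homogenized system with boundary values $F^\ep(x,x/\ep)$, where $F^\ep$ is periodic in its second variable. We do not then cut the boundary into flat pieces, and we use no Diophantine condition. Instead we measure $F^\ep(x,x/\ep)-\bar g(x)$ in $W^{-1/q,q}(\partial\Omega)$. H\"older functions are multipliers on this space, so the limited regularity of $F^\ep$ in $x$ does no harm. For smooth coefficients, a Fourier expansion as in~\cite{ASS} reduces matters to a single plane wave. For rough coefficients, we combine a monotonicity argument for the energy with the smoothing method of lattice point theory; compare~\cite{Ra}.

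\subsection{Notations and basic definitions}

We write $\e(t):=\exp(2\pi it)$ and $\e_\zeta(x):=\e(\zeta\cdot x)$, and $\langle\cdot\rangle$ is the mean over $\T^d$. The constants $c,C>0$ never depend on $\ep$, $\xi$ or $\zeta$. In the upper bounds we may assume $\ep\le\ep_0(\Omega)$ small.

A \emph{chart} is a parametrization of a piece of $\partial\Omega$ which, after permuting coordinates, reads $X(x)=(x,\varphi(x))$ for $x$ in a ball $B\subseteq\R^{d-1}$. We extend $\varphi$ to $\R^{d-1}$ with bounded first and second derivatives. We cover $\partial\Omega$ by finitely many sets $X(\frac14B)$ and fix a subordinate partition of unity. In each chart, it gives a Lipschitz function $\psi$ supported in $\frac14B$. We also fix $K\ge0$, smooth, of integral one and supported in the unit ball of $\R^{d-1}$, and we set $K_s:=s^{1-d}K(\cdot/s)$.

Let $\mathcal U$ be the set of translates of the domains $\ep^{-1}\Omega$ with $\ep\le\ep_0$. For $U\in\mathcal U$, set $d_U(z):=1+\dist(z,U^c)$. Functions in $H^1_0(U)$ are extended by zero. A \emph{solution} is a weak solution of $\nabla\cdot\a\nabla u=0$, and an \emph{adjoint solution} is one for $\a^*$. For $p\in\R^{d\times L}$, let $\ell^p$ be the linear function with gradient $p$. Let $\chi^p\in H^1(\T^d)$ be the adjoint corrector, so that $\ell^p+\chi^p$ is an adjoint solution in $\R^d$ and $\langle\chi^p\rangle=0$.

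We use the following known results, for both $\a$ and $\a^*$, with $U\in\mathcal U$.
\begin{enumerate}
\item[(A)] If $r\ge1$ and $u\in H^1(B_r(z))$ is a solution in $U\cap B_r(z)$ which vanishes outside $U$, then
\[
\|\nabla u\|_{L^2(B_1(z))}\le Cr^{-d/2}\|\nabla u\|_{L^2(B_r(z))}.
\]
This is the large-scale Lipschitz estimate of Avellaneda and Lin~\cite{AL}. See~\cite[Theorem 1.1]{Z1} for the boundary case with measurable coefficients.

\item[(B)] There is $p_0>2$ such that, if $u\in H^1(B_4(z))$ is a solution in $U\cap B_4(z)$ and equals a Lipschitz function $G$ outside $U$, then
\[
\|\nabla u\|_{L^{p_0}(B_3(z))}\le C\|\nabla u\|_{L^2(B_4(z))}+C\|\nabla G\|_{L^\infty(B_4(z))}.
\]
If $\a$ is continuous, any $p_0<\infty$ is allowed. These are the Meyers and Calder\'on--Zygmund estimates.

\item[(C)] If $\a$ is smooth, the Poisson kernel of~\eqref{e.DP} at $(x_0,x)$ is bounded by $C\dist(x_0,\partial\Omega)|x_0-x|^{-d}$; see~\cite[Theorem 3]{AL}. This applies to $\bar\a$ and defines the solution of~\eqref{e.hom} for bounded data.

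\item[(D)] Let $\a$ and $f$ be smooth and periodic, and $|n|=1$. The half-space $\{(y-\theta)\cdot n<0\}$ carries a unique bounded solution with boundary values $f$. It equals $\mathcal V(y+tn,t)$ with $t=(\theta-y)\cdot n$. Here $\mathcal V$ is independent of $\theta$, and each of its derivatives is bounded on $\T^d\times[0,1]$ uniformly in $n$. See~\cite[Section 2]{GVM} and~\cite[Section 2]{SZ2}.
\end{enumerate}
We also use van der Corput's first and second derivative tests~\cite[Chapter VIII]{St}, and the elementary fact that $|\{|f|\le t\}|\le C_lt^{1/l}$ if $|f^{(l)}|\ge1$ on an interval.

\subsection{Outline of the paper}

Section~\ref{s.waves} relates plane waves to the volume $V$. Section~\ref{s.ergodic} contains the ergodic theorem needed for Theorem~\ref{t.2}. The function $F^\ep$ is introduced in Section~\ref{s.twoscale}, and its regularity is studied in Section~\ref{s.half}. The main results are proved in Section~\ref{s.proofs}.

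\section{Plane waves and the volume of the boundary layer}\label{s.waves}

For $q\in(1,\infty)$, with conjugate exponent $q'$, and bounded $D$ on $\partial\Omega$, set
\[
\|D\|_{*,q}:=\sup\Big\{\Big|\int_{\partial\Omega}D\cdot\Phi\Big|:\ \|\Phi\|_{W^{1,q'}(\Omega)}\le1\Big\}.
\]

\begin{lemma}\label{l.norm}
\begin{enumerate}
\item[(i)] The solution $w$ of the homogenized system with boundary values $D$ satisfies $\|w\|_{L^q(\Omega)}\le C\|D\|_{*,q}$. Moreover $\|\e_\zeta\|_{*,q}\le C\|E_\zeta\|_{L^q(\Omega)}$.
\item[(ii)] If $\beta\in(\frac1q,1]$, then $\|fD\|_{*,q}\le C\|f\|_{C^{0,\beta}(\partial\Omega)}\|D\|_{*,q}$.
\item[(iii)] We have $\displaystyle\|D\|_{*,q}^q\le C\sum_{\rm charts}\int_0^1\|K_s*(\psi\,D\circ X)\|_{L^q(\R^{d-1})}^q\,ds$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\bar v\in W^{2,q'}\cap W^{1,q'}_0(\Omega)$ and $f=-\nabla\cdot\bar\a^*\nabla\bar v$, then
\begin{equation}\label{e.green}
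\int_\Omega w\cdot f=-\int_{\partial\Omega}D\cdot(n\cdot\bar\a^*\nabla\bar v).
\end{equation}
The first claim in (i) follows from the classical estimate $\|\bar v\|_{W^{2,q'}}\le C\|f\|_{L^{q'}}$. For the second, use~\eqref{e.green} for the Laplacian, choosing $\bar v$ by the trace theorem so that $\partial_n\bar v=\Phi$. Part (ii) holds because $C^{0,\beta}$ functions multiply the trace space $W^{1/q,q'}(\partial\Omega)$.

For (iii), flatten the boundary and absorb the Jacobian and a cutoff in $\Phi$. We must then bound $\int D_0\,\Phi(\cdot,0)$, where $D_0=\psi\,D\circ X$, and $\Phi$ is bounded in $W^{1,q'}(\R^{d-1}\times(0,1))$ with $\Phi(\cdot,1)=0$. Since $\partial_sK_s=-\nabla\cdot(xK)_s$,
\[
\frac d{ds}\int(K_s*K_s*D_0)\,\Phi(\cdot,s)=\int(K_s*K_s*D_0)\,\partial_s\Phi+2\int\big((xK)_s*K_s*D_0\big)\cdot\nabla_x\Phi .
\]
Integrate in $s$ and apply the inequalities of Young and H\"older.
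\end{proof}

The geometric assumption in Theorem~\ref{t.1} is used only through the next lemma.

\begin{lemma}\label{l.geom}
Let $\Omega$ be convex or of finite type. The charts can be chosen so that each has unit vectors $v_1,\dots,v_J\in\R^{d-1}$ with the following properties, for every $\phi=\zeta\cdot X$. We write $\partial_l:=v_l\cdot\nabla$.
\begin{enumerate}
\item[(a)] $|\nabla^2\phi|\le C\sum_l|\partial_l^2\phi|$, and every segment in $B$ parallel to $v_l$ splits into at most $C$ intervals on which $\partial_l\phi$ is monotone.
\item[(b)] For $x\in\frac12B$ and $s,\tau\in(0,c]$,
\[
\osc_{B_{\tau s}(x)}\phi\le C\tau\max_l\osc_{[x-sv_l,x+sv_l]}\phi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Omega$ is convex, take the coordinate vectors and their normalized pairwise sums. Up to sign $\phi$ is convex, so (a) is clear. Let $M$ be the maximum in (b). Then $\phi-\phi(x)\le M$ on the convex hull of the segments, which contains $B_{s/\sqrt d}(x)$. By convexity, $|\phi-\phi(x)|\le\sqrt d\,\tau M$ on $B_{\tau s}(x)$.

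If $\Omega$ is of type $k$, pick $i\in[2,k]$ with $\nabla^i\varphi\ne0$ at the center of the chart. Choose the $v_l$ in the open cone where $(v\cdot\nabla)^i\varphi\ne0$ at that point, in such a way that no nonzero homogeneous polynomial of degree at most $k$ vanishes at all of them. Shrink $B$ so that $|\partial_l^i\varphi|\ge c$ on $B$. Then (a) follows from Rolle's theorem. Let $Q(s):=\sum_{j=1}^ks^j|\nabla^j\phi(x)|$, so that $Q(s)\ge c|\zeta_d|s^k$. The Taylor remainder of $\phi$ on $B_s(x)$ is at most $C|\zeta_d|s^{k+1}\le CsQ(s)$. Hence, for small $s$, both $\osc_{B_s(x)}\phi$ and the maximum in (b) are comparable to $Q(s)$. Since $Q(\tau s)\le\tau Q(s)$, we get (b).
\end{proof}

Taking $s=cr_\zeta(x)$ in (b), we obtain
\begin{equation}\label{e.small}
\mathop{\osc}_{x'\in B_{\tau r_\zeta(x)}(x)\cap\partial\Omega}\zeta\cdot x'\le C\tau\qquad\text{for }x\in\partial\Omega,\ \tau\in(0,c].
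\end{equation}
Note also that $r_\zeta$ is $1$-Lipschitz, and that $r_\zeta\ge1/(2|\zeta|)$ if $|\zeta|\ge1$.

\begin{proposition}\label{p.volume}
Let $\Omega$ be convex or of finite type and $|\zeta|\ge2$. Then $\|\e_\zeta\|_{*,q}^q\le CV(\zeta)$ for $q>2$, and $\|\e_\zeta\|_{*,2}^2\le CV(\zeta)\log|\zeta|$.
\end{proposition}

\begin{proof}
We may assume that $\sup r_\zeta$ is below any given small constant, since otherwise $V(\zeta)\ge c$. Fix a chart and write $\phi=\zeta\cdot X$ and $r=r_\zeta\circ X$. We index the lines parallel to $v_l$ by $v_l^\perp$. Let $R_l$ be the supremum of $r$ on the part of such a line lying in $\frac14B$, or zero if this part is empty. Since $r$ is Lipschitz, $R_l^2$ is at most $C$ times the integral of $r$ along the line in $B$. Thus
\begin{equation}\label{e.R}
\int_{v_l^\perp}R_l^2\le CV(\zeta).
\end{equation}

\emph{Step 1. The critical set.} Let $x\in\frac14B$. As $r(x)<1$, the oscillation of $\phi$ on $B_{2r(x)}(x)$ exceeds one. By Lemma~\ref{l.geom}(b), there is a constant $A$ such that, for some $l$,
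\begin{equation}\label{e.steep}
\sup_{|t|\le Ar(x)}|\partial_l\phi(x+tv_l)|\ge\frac1{2Ar(x)}.
\end{equation}
Let $S:=\{x\in\frac14B:r|\nabla\phi|\le\frac1{8A}\}$, and let $S_l$ be the subset of $S$ where~\eqref{e.steep} holds. Suppose $x\in S_l$ and $2^{-i-1}<r(x)\le2^{-i}$. On the line through $x$ parallel to $v_l$, the point $x$ is then within distance $A2^{-i}$ of a boundary point of $\{|\partial_l\phi|<2^i/(4A)\}$. By Lemma~\ref{l.geom}(a), there are at most $C$ such boundary points. Summing over $i$ with $2^{-i}\le2R_l$, we find that $S_l$ meets the line in a set of length at most $CR_l$.

\emph{Step 2. Integration by parts.} Let $\kappa$ be smooth, zero on $[0,\frac1{16A}]$ and one on $[\frac1{8A},\infty)$. Set
\[
Y:=\kappa(r|\nabla\phi|)\frac{\nabla\phi}{2\pi i|\nabla\phi|^2}.
\]
Then $|Y|\le Cr$ and
\[
\e(\phi)=\nabla\cdot\big(Y\e(\phi)\big)+\big(1-\kappa(r|\nabla\phi|)-\nabla\cdot Y\big)\e(\phi).
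\]
We have $|\nabla r|\le C$, and $|\nabla\phi|\ge c/r$ on the support of $Y$. On $\frac14B$, the last term is therefore bounded by $C\sum_lZ_l$, where
\[
Z_l:=\mathbf 1_{S_l}+\frac{|\partial_l^2\phi|}{|\partial_l\phi|^2+r^{-2}}\mathbf 1_{\frac14B}.
\]
Use Step 1, and take $\partial_l\phi$ as the variable on each interval of monotonicity. The integral of $Z_l$ along a line parallel to $v_l$ is then at most
\[
CR_l+C\int_\R\frac{dt}{t^2+R_l^{-2}}\le CR_l .
\]
Let $\tilde r$ be $r$ times a cutoff equal to one on $\frac14B$ and supported in $B$. We have shown that
\begin{equation}\label{e.two}
|K_s*(\psi\e(\phi))|(x)\le C\min\Big\{1,\fint_{B_s(x)}\frac{\tilde r}s\Big\}+C\sum_l\min\Big\{1,\fint_{B_s(x)}Z_l\Big\}.
\end{equation}

\emph{Step 3. Integration over scales.} Since $\tilde r$ is Lipschitz, either $\tilde r\ge s$ on $B_s(x)$ or $\tilde r\le Cs$ on $B_s(x)$. So the first term in~\eqref{e.two} is at most $C\fint_{B_s(x)}\min\{1,\tilde r/s\}$. Its contribution to Lemma~\ref{l.norm}(iii) is at most
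\[
C\int\int_0^1\min\{1,\tilde r/s\}^q\,ds\,dx\le CV(\zeta).
\]
For the other terms, let $R_{l,s}$ be the average of $R_l$ over balls of radius $s$ in $v_l^\perp$. Along a line parallel to $v_l$, the function $\fint_{B_s(\cdot)}Z_l$ has integral at most $CR_{l,s}$ and supremum at most $CR_{l,s}/s$. The $q$-th power of the $l$-th term thus has line integral at most $CsH(R_{l,s}/s)$, where $H(t):=\min\{t,t^q\}$. As $H$ is comparable to a convex function, Jensen's inequality lets us replace $R_{l,s}$ by $R_l$ after integrating over $v_l^\perp$. We obtain
\begin{equation}\label{e.refined}
\|\e_\zeta\|_{*,q}^q\le CV(\zeta)+C\sum_{{\rm charts},\,l}\int_{v_l^\perp}\Big(R_l^2+R_l^q\int_{R_l}^1s^{1-q}\,ds\Big).
\end{equation}
The integrand is at most $CR_l^2$ if $q>2$, and at most $CR_l^2\log|\zeta|$ if $q=2$. We conclude by~\eqref{e.R}.
\end{proof}

\section{Quantitative ergodic theorem for rough functions}\label{s.ergodic}

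For a function $F$ of $(x,\theta)$, let $\osc_hF(x,\theta)$ be its oscillation on the ball of radius $h$ around $(x,\theta)$.

\begin{proposition}\label{p.ergodic}
Let $\Omega$ be of type $k\ge3$ and $q\in(1,\infty)$. Let $0<\gamma\le\alpha<1$ with $3\alpha+\gamma>3$. Assume that $F:\partial\Omega\times\T^d\to[-1,1]$ is continuous and that, for all $x\in\partial\Omega$ and $h\in[\ep^{1/2},1]$,
\begin{equation}\label{e.osc}
\osc_hF\le h^\gamma,\qquad\langle\osc_hF(x,\cdot)\rangle\le h^\alpha .
\end{equation}
Then $\|F(x,x/\ep)-\langle F(x,\cdot)\rangle\|_{*,q}^q$ is bounded by the right side of~\eqref{e.typek}, with $C=C(q,\alpha,\gamma,\Omega)$.
\end{proposition}

\begin{proof}
Choose the charts so that each has a vector $v\in\Z^{d-1}$ and $l\in[2,k]$ with $|(v\cdot\nabla)^l\varphi|\ge c$ on $B$. Fix a chart. Let $f(x,\theta):=\psi(x)F(X(x),\theta)$, which satisfies~\eqref{e.osc} up to constants, and set
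\[
D[f](x):=f(x,X(x)/\ep)-\langle f(x,\cdot)\rangle .
\]
For $s\in[\ep,1]$, let $s_*:=\min\{s,\ep^{1/k}\}$ and $\rho:=(\ep/s_*)^{1/(k-1)}$, so that $s_*\le\ep^{1/k}\le\rho\le1$. We claim that
\begin{equation}\label{e.claim}
\|K_s*D[f]\|_{L^1}\le C\rho,\qquad\|K_s*D[f]\|_{L^\infty}\le C\min\{1,\rho/s\}.
\end{equation}
By Lemma~\ref{l.norm}(iii), this bounds the quantity to be estimated by
\[
C\ep+C\int_\ep^{\ep^{1/k}}(\ep/s)^{\frac1{k-1}}\,ds+C\ep^{q/k}\int_{\ep^{1/k}}^1s^{1-q}\,ds,
\]
which gives the result. In proving~\eqref{e.claim}, we may assume that $\rho$ is small.

\emph{Step 1. Smoothing from above and below.} Let $h:=\rho^{1/\alpha}$. Since $\alpha>\frac34$, we have $h\ge\ep^{1/2}$. Let $J_h$ be a nonnegative mollifier of radius $h$ in $(x,\theta)$, and set $f^\pm:=J_h*(f\pm\osc_{2h}f)$. Then
\[
f^-\le f\le f^+,\qquad\langle f^+-f^-\rangle\le C\rho,\qquad|\nabla^if^\pm|\le Ch^{-i}\osc_{3h}f\quad(i=1,2).
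\]
Hence $D[f^-]-C\rho\le D[f]\le D[f^+]+C\rho$. Since $K\ge0$ and $K_s*D[f]$ has bounded support, it suffices to prove~\eqref{e.claim} for $f^\pm$.

Let $\sigma:=\frac12(\alpha+\gamma)$ and fix $\beta\in(\frac12,\sigma+\alpha-1)$. By~\eqref{e.osc}, we have $\|\osc_tf(x,\cdot)\|_{L^2(\T^d)}\le Ct^\sigma$ for $t\ge h$. A translation by $\tau$ in $\theta$ therefore changes $f^\pm(x,\cdot)$ by at most $C|\tau|^\sigma$ in $L^2$; for $|\tau|\le h$, use the gradient bound. Interpolation gives $\|\nabla f^\pm(x,\cdot)\|_{H^\beta}\le Ch^{\sigma-1-\beta}\le C/\rho$. Since $\beta<\sigma$ and $s_*\le\rho$, we get
\begin{equation}\label{e.sob}
\|f^\pm(x,\cdot)\|_{H^\beta(\T^d)}+s_*\|\nabla_{x,\theta}f^\pm(x,\cdot)\|_{H^\beta(\T^d)}\le C.
\end{equation}

\emph{Step 2. Averaging along tangent planes.} Let $\Theta$ be an even Schwartz function on $\R^{d-1}$ with $\widehat\Theta(0)=1$ and $\widehat\Theta$ compactly supported in $B_{1/2}$. With $f_0:=f^\pm-\langle f^\pm\rangle$, set
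\[
\tilde D(x):=\int\Theta(z)f_0\big(x,X(x)/\ep+\nabla X(x)z\big)\,dz .
\]
Taylor's formula gives $|\tilde D-\Theta_\ep*D[f^\pm]|\le C\ep/h$. Also $\|K_s-K_s*\Theta_\ep\|_{L^1}\le C\ep/s$. Both bounds are at most $C\rho$, so we may replace $D[f^\pm]$ by $\tilde D$ in~\eqref{e.claim}.

Writing $\xi=(\xi',j)\in\Z^{d-1}\times\Z$, we have
\[
\tilde D=\sum_\xi c_\xi\,\e(\xi\cdot X/\ep),\qquad c_\xi(x):=\widehat{f_0}(x,\xi)\,\widehat\Theta(\xi'+j\nabla\varphi(x)).
\]
The terms with $j=0$ vanish. For each $x$ and $j$, at most one $\xi'$ contributes. By~\eqref{e.sob},
\begin{equation}\label{e.coef}
\sum_\xi|j|^{2\beta}\big(|c_\xi|+s_*|\nabla c_\xi|\big)^2\le C.
\end{equation}

\emph{Step 3. Restriction to lines.} Parametrize a line by $x_0+tv$, and regard $\varphi$ as a function of $t$. Let $I_t:=[t-s_*,t+s_*]$. When this segment lies in $B$, define
\[
w_{j,m}(t):=\frac1{s_*}\sup_{I\subseteq I_t}\Big|\int_I\e\Big(\frac{m\tau+j\varphi(\tau)}\ep\Big)d\tau\Big|,\qquad
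Z:=\Big(\sum_{j\ne0}|j|^{-2\beta}\sup_{m\in\Z}w_{j,m}^2\Big)^{1/2},
\]
where $I$ ranges over intervals. Otherwise put $Z=0$. Note that $Z\le C$ and that $\xi'\cdot v\in\Z$. Integrate by parts in each term of $\tilde D$, and then use the Cauchy--Schwarz inequality with~\eqref{e.coef}. For Lipschitz $\eta$, this gives
\[
\Big|\fint_{I_t}\eta\tilde D\Big|\le CZ(t)\sup_{I_t}\big(|\eta|+s_*|\eta'|\big).
\]
Integrating in $t$ and over all parallel lines, we get $|K_s*\tilde D|(x)\le C\fint_{B_{Cs}(x)}Z$. So~\eqref{e.claim} follows once we show that $\int Z\,dt\le C\rho$ on each line.

\emph{Step 4. The integral of $Z$.} Let $\varkappa(t):=\rho^{2-k}\inf_{I_t}|\varphi''|$ and $\Lambda\ge1$. The sublevel sets of $|\varphi''|$ consist of at most $C$ intervals. By the sublevel set estimate and $s_*\le\rho$,
\begin{equation}\label{e.sub}
|\{\varkappa\le2\Lambda\}|\le C\rho\Lambda^{1/(k-2)}\le C\rho\Lambda .
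\end{equation}
Fix $p\in(1,2)$ with $p(\beta+\frac12)>2$. If $\varkappa(t)\ge\Lambda$, then $I_t$ lies in one of at most $C$ intervals on which $|\varphi''|\ge\Lambda\rho^{k-2}$. Let $t_0$ minimize $|m+j\varphi'|$ on that interval, and set
\[
\mu^2:=\frac{\ep}{|j|\Lambda\rho^{k-2}}=\frac{s_*\rho}{|j|\Lambda}.
\]
The second derivative test gives $w_{j,m}(t)\le C\mu/s_*$. If $|t-t_0|\ge2s_*$, the first derivative test gives $w_{j,m}(t)\le C\min\{1,\mu^2/(s_*|t-t_0|)\}$. Hence
\[
\int_{\{\varkappa\ge\Lambda\}}w_{j,m}^p\le C\big(s_*^{1-p}\mu^p+\mu^2/s_*\big)\le C\rho\,(|j|\Lambda)^{-p/2}.
\]
We sum this over $|m|\le C|j|$. For larger $|m|$, the first derivative test gives $w_{j,m}\le C\ep/s_*\le C\rho/\Lambda$, because $\Lambda\rho^{k-2}\le C$ unless the set is empty. Since $p<2$,
\[
\int_{\{\varkappa\ge\Lambda\}}Z^p\le C\rho\Lambda^{-p/2}\sum_{j\ne0}|j|^{1-p/2-p\beta}\le C\rho\Lambda^{-p/2}.
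\]
By~\eqref{e.sub} and H\"older's inequality, the integral of $Z$ over $\{\Lambda\le\varkappa\le2\Lambda\}$ is at most $C\rho\Lambda^{1/2-1/p}$. This is summable over dyadic $\Lambda\ge1$. The set $\{\varkappa\le1\}$ contributes at most $C\rho$.
\end{proof}

\section{Two-scale expansion and the boundary density}\label{s.twoscale}

In this section $\a$ is only measurable. For $U\in\mathcal U$, fix a maximal $\frac12$-separated set $\{z_j\}_{j\ge1}\subseteq\partial U$. Fix also $\eta_j\in C_c^\infty(B_2(z_j))$, bounded in $C^1$, whose sum equals one within distance one of $\partial U$. We make these choices commute with translations of $U$. A ball of radius $r\ge1$ contains at most $Cr^{d-1}$ of the points $z_j$.

\begin{lemma}\label{l.decay}
Let $U\in\mathcal U$ and $z\in\R^d$.
\begin{enumerate}
\item[(i)] If $f$ is supported in $B_2(z_0)$ and $w\in H^1_0(U)$ solves $-\nabla\cdot\a\nabla w=\nabla\cdot f$ in $U$, then
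\[
\|\nabla w\|_{L^2(B_1(z))}+d_U(z)^{-1}\|w\|_{L^2(B_1(z))}\le C(1+|z-z_0|)^{-d}\|f\|_{L^2}.
\]
\item[(ii)] Let $G$ have $H^1$ norm at most one on each unit ball. If $u\in G+H^1_0(U)$ is a solution in $U$, then
\[
\|u\|_{L^2(B_1(z))}+d_U(z)\|\nabla u\|_{L^2(B_1(z))}\le C.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=\frac13|z-z_0|$. For $r\le4$, the gradient bound in (i) is the energy estimate. Otherwise, apply (A) near $z_0$ to the adjoint problem with a source $\nabla\cdot f'$ supported outside $B_r(z_0)$. By duality, $\|\nabla w\|_{L^2(B_r(z_0)^c)}\le Cr^{-d/2}\|f\|_{L^2}$. Now apply (A) in $B_r(z)$.

To bound $w$, use Poincar\'e's inequality along a chain of unit balls from $z$ to $U^c$. If $2d_U(z)\le1+|z-z_0|$, follow a shortest segment. Otherwise follow a ray pointing away from $z_0$, which gives $C(1+|z-z_0|)^{1-d}\|f\|_{L^2}$.

For (ii), write $u=\sum_j(\eta_jG+w_j)$ in $U$, with $w_j$ as in (i) for $f=\a\nabla(\eta_jG)$. Then use $\sum_j(1+|z-z_j|)^{-d}\le C/d_U(z)$.
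\end{proof}

Let $\Psi_U^p\in H^1_0(U)$ be the Dirichlet corrector, for which $\ell^p+\Psi^p_U$ is an adjoint solution in $U$. Then $W_U^p:=\chi^p-\Psi_U^p$ is an adjoint solution in $U$, and Lemma~\ref{l.decay}(ii) gives
\begin{equation}\label{e.corr}
\|\Psi_U^p\|_{H^1(B_1(z))}+\|W_U^p\|_{L^2(B_1(z))}+d_U(z)\|\nabla W_U^p\|_{L^2(B_1(z))}\le C|p|.
\end{equation}
Fix a radial $\vartheta\in C_c^\infty(B_1)$ on $\R^d$ whose integral over each hyperplane through the origin is one. For $x\in\partial\Omega$ and $\theta\in\R^d$, define the \emph{boundary density} $F^\ep(x,\theta)\in\R^L$ by
\begin{equation}\label{e.F}
F^\ep(x,\theta)\cdot b:=\int_U\a\nabla G\cdot(p+\nabla\Psi_U^p),\qquad b\in\R^L,
\end{equation}
where, with $n=n(x)$,
\[
U=\theta+\ep^{-1}(\Omega-x),\qquad G=\vartheta(\cdot-\theta)\,g(x,\cdot),\qquad p=n\otimes(n\cdot\bar\a^*n)^{-1}b .
\]
The function $F^\ep$ is periodic in $\theta$, and it is bounded uniformly in $\ep$ by~\eqref{e.corr}. It is continuous, because translating $U$ amounts to translating $\a$, and translations are continuous in measure.

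\begin{proposition}\label{p.reduction}
Let $\tilde u^\ep$ solve the homogenized system with boundary values $F^\ep(x,x/\ep)$. If $q\in[2,\infty)$ and $\frac1q\ge\frac1{p_0}-\frac1d$, then $\|u^\ep-\tilde u^\ep\|_{L^q(\Omega)}^q\le C\ep$.
\end{proposition}

\begin{proof}
Let $U=\ep^{-1}\Omega$, $u=u^\ep(\ep\,\cdot)$ and $\tilde u=\tilde u^\ep(\ep\,\cdot)$. We must show that $\|u-\tilde u\|_{L^q(U)}^q\le C\ep^{1-d}$.

\emph{Step 1. Expansion of the adjoint problem.} Let $\|f\|_{L^2(U)}=1$, and let $v,\bar v\in H_0^1(U)$ solve $-\nabla\cdot\a^*\nabla v=f=-\nabla\cdot\bar\a^*\nabla\bar v$. By $H^2$ regularity and scaling, $\bar v|_U$ has an extension with $\|\nabla^2\bar v\|_{L^2(\R^d)}\le C$. Let $P$ be a mollification of its gradient at scale one. Then
\begin{equation}\label{e.P}
\|P-\nabla\bar v\|_{L^2(U)}^2+\int_{\R^d}\sup_{B_1(z)}|\nabla P|^2\,dz+\int_{\partial U}\sup_{B_1(z)}|P-\nabla\bar v(z)|^2\,dz\le C.
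\end{equation}
The last term is bounded by the trace and Poincar\'e inequalities on balls of fixed size.

We regard $\Psi=\Psi_U$, $W=W_U$ and $\chi$ as linear maps of $p$, and set $\Delta:=v-\bar v-\Psi P\in H^1_0(U)$. By~\eqref{e.corr} and~\eqref{e.P}, we have $\|\Psi\nabla P\|_{L^2}\le C$. Therefore
\[
\int\nabla\Delta\cdot\a^*\nabla\Delta=\int\nabla\Delta\cdot\big(\bar\a^*-\a^*(I+\nabla\chi)\big)P+\int\nabla\Delta\cdot\a^*(\nabla W)P+O(\|\nabla\Delta\|_{L^2}).
\]
The periodic field in the first integral on the right is divergence free with mean zero. It is thus the divergence of a skew-symmetric field in $H^1(\T^d)$. Moving this derivative onto $P$ bounds the integral by $C\|\nabla\Delta\|_{L^2}$. Since $W$ is an adjoint solution, the second integral is at most
\[
C\int|\Delta||\nabla W||\nabla P|\le C\|\Delta/d_U\|_{L^2}\le C\|\nabla\Delta\|_{L^2},
\]
by~\eqref{e.corr}, \eqref{e.P} and Hardy's inequality. We conclude that
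\begin{equation}\label{e.exp}
\|\nabla v-(I+\nabla\Psi)P\|_{L^2(U)}\le C.
\end{equation}

\emph{Step 2. The case $q=2$.} Set $G_z:=\vartheta(\cdot-z)g(\ep z,\cdot)$ and $\mathcal G:=\int_{\partial U}G_z\,dz$. Let $u'\in\mathcal G+H^1_0(U)$ be the solution in $U$. The function $\mathcal G(y)-g(\ep y,y)$ has bounded gradient and is $O(\ep)$ on $\partial U$. After a cutoff at distance $\ep$ from $\partial U$, its $H^1$ norm on unit balls is $O(\ep^{1/2})$. Lemma~\ref{l.decay}(ii) then gives $\|u-u'\|_{L^2(U)}^2\le C\ep^{1-d}$.

Since $\|\mathcal G\|_{H^1}^2\le C\ep^{1-d}$, we get from~\eqref{e.exp} and~\eqref{e.P} that
\begin{align*}
\int_Uu'\cdot f&=\int_U\mathcal G\cdot f-\int_U\a\nabla\mathcal G\cdot\nabla v\\
&=-\int_{\partial U}\Big(\int_U\a\nabla G_z\cdot(I+\nabla\Psi)\nabla\bar v(z)\Big)dz+O\big(\ep^{\frac{1-d}2}\big).
\end{align*}
On $\partial U$ we have $\nabla\bar v=n\otimes(n\cdot\bar\a^*n)^{-1}b$ with $b=n\cdot\bar\a^*\nabla\bar v$. The inner integral is therefore $F^\ep(\ep z,z)\cdot b$. By~\eqref{e.green}, the main term equals $\int_U\tilde u\cdot f$. This proves the case $q=2$.

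\emph{Step 3. The case $q>2$.} By Lemma~\ref{l.decay}(ii) and (B), we have $\|\nabla u\|_{L^{p_0}(B_1(z))}\le C/d_U(z)$. By (C), $\tilde u$ is bounded, and so $|\nabla\tilde u|\le C/\dist(\cdot,\partial U)$. Sobolev's inequality gives
\[
\|u-\tilde u\|_{L^q(U\cap B_1(z))}\le C\|u-\tilde u\|_{L^2(U\cap B_1(z))}+C/d_U(z).
\]
Both terms on the right are bounded, so their $q$-th powers are controlled by their squares. Integrate over $z\in U$, and use Step 2 and $\int_Ud_U^{-2}\le C\ep^{1-d}$.
\end{proof}

\section{Stability of the boundary density and the half-space limit}\label{s.half}

Set $\gamma:=1-2/p_0$. If $\a=\a^*$, let $\alpha$ be any number in $[\gamma,1)$. Otherwise let $\alpha:=\gamma$.

We first measure the local effect of moving the boundary by $t\in(0,\frac14]$. Fix $g_0=g(x,\cdot)$ and a unit vector $n$. We call $(U,u,G)$ \emph{$t$-flat at $z$} if the following hold:
\begin{itemize}
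\item $U\in\mathcal U$, and inside $B_4(z)$ it contains $\{(y-z)\cdot n<-t\}$ and is contained in $\{(y-z)\cdot n<t\}$;
\item $G=\phi g_0+\ell$, with $\phi$ scalar, $\ell$ affine, $\|\phi\|_{H^{d+1}(\R^d)}\le1$ and $\|\ell\|_{H^1(B_4(z))}\le1$;
\item $\|u\|_{H^1(B_4(z))}\le1$, $u=G$ outside $U$, and $u$ is a solution in $U\cap B_4(z)$.
\end{itemize}
Let $\mu_t(z)$ be the supremum of
\begin{equation}\label{e.mu}
\Big|\int\a\nabla u\cdot\nabla\big(\eta(u'-G')\big)\Big|+\Big|\int\a\nabla\big(\eta(u-G)\big)\cdot\nabla u'\Big|
\end{equation}
over $t$-flat triples $(U,u,G)$ for $\a$ and $(U',u',G')$ for $\a^*$, and over $\eta\in C_c^1(B_2(z))$ with $\|\eta\|_{C^1}\le1$. This function is periodic. Means of such suprema are understood as upper integrals.

\begin{lemma}\label{l.local}
We have $\mu_t\le Ct^\gamma$ and $\langle\mu_t\rangle\le Ct^\alpha$, uniformly in $x$ and $n$.
\end{lemma}

\begin{proof}
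The two integrals in~\eqref{e.mu} are treated alike. Call the first one $I$, and write $w=u-G$ and $w'=u'-G'$.

\emph{Step 1. The uniform bound.} Since $u$ is a solution below height $-t$, we may multiply $\eta$ by a cutoff in $(y-z)\cdot n$ which vanishes below $-2t$ and equals one above $-\frac32t$. Let $S:=B_3(z)\cap\{|(y-z)\cdot n|<2t\}$. As $w'=0$ above height $t$, Poincar\'e's inequality in the direction $n$ gives
\[
|I|\le C\|\nabla u\|_{L^2(S)}\|\nabla w'\|_{L^2(S)}.
\]
By (B) and H\"older's inequality, this is at most $Ct^\gamma$. It remains to bound the mean when $\a=\a^*$, which is needed only for Theorem~\ref{t.2}.

\emph{Step 2. Localization to a thin cylinder.} Let $\tau:=t^\delta$ with $\delta>0$ small. We may assume $10t\le\tau\le\frac1{20}$. Cover $\T^d$ by $C\tau^{-d}$ balls of radius $\tau$, and let $z$ range over one of them. Use coordinates $(y',y_d)$ centered in that ball with $n=e_d$, and set $Q:=\{|y'|<3,\ |y_d|<4\tau\}$.

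Give $H_0^1(Q)$ the scalar product $(f,f')_\a:=\int_Q\a\nabla f\cdot\nabla f'$. For an open set $O$ and $f\in H^1(Q)$, let $\Pi_Of\in H^1_0(Q\cap O)$ represent $(f,\cdot)_\a$ on $H_0^1(Q\cap O)$. Write $\Pi_s:=\Pi_{\{y_d<s\}}$.

Let $\kappa_1(y_d)$ equal one near $-4\tau$ and zero above $-3\tau$. Let $\kappa_2(y')$ equal one near $|y'|=3$ and zero for $|y'|\le\frac52$. Decompose $u=f+f_1+w_0$, where
\[
f:=(1-\kappa_1)G+\kappa_1u,\qquad f_1:=(1-\kappa_1)\kappa_2w,\qquad w_0:=(1-\kappa_1)(1-\kappa_2)w .
\]
Since $w_0\in H_0^1(Q\cap U)$ and $\Pi_Uu=0$, we have $w_0=-\Pi_Uf-\Pi_Uf_1$.

The function $\Pi_Uf_1$ is a solution in $Q\cap U\cap\{|y'|<\frac52\}$. By the inequalities of Caccioppoli and Poincar\'e, its energy in $\{|y'|<r\}$ is at least halved when $r\le\frac52$ decreases by $C\tau$. Its $H^1$ norm on $\{|y'|<\frac94\}$ is thus at most $Ce^{-c/\tau}$. In that region, and up to this error, $u=f-\Pi_Uf$, and $w=-\Pi_Uf$ where $y_d>-3\tau$. Define $f'$ from $u'$ in the same way.

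In $I$, we may replace $\eta$ by its product $\tilde\eta$ with a cutoff vanishing below $-3\tau$ and equal to one above $-2\tau$. Hence
\[
I=-(f-\Pi_Uf,\ \tilde\eta\,\Pi_{U'}f')_\a+O(t).
\]
Write $\Pi_\pm:=\Pi_{z_d\pm t}$. Since $\tilde\eta\,\Pi_-f'\in H^1_0(Q\cap U)$, we may replace $\Pi_{U'}$ by $\Pi_{U'}-\Pi_-$. The second argument lies in the range of $\Pi_+$, so we may then replace the first by $(\Pi_+-\Pi_U)f$. The projections are nested and orthogonal, and so
\begin{equation}\label{e.nested}
|I|\le C\tau^{-1}\|(\Pi_+-\Pi_-)f\|_\a\,\|(\Pi_+-\Pi_-)f'\|_\a+Ct.
\end{equation}

\emph{Step 3. Averaging in $z_d$.} Let $Q':=\{|y'|<3+\tau,\ -5\tau<y_d<-2\tau\}$. Consider the Hilbert space of triples $(\phi,\ell,u)$ with $\phi\in H^{d+1}(\R^d)$, $\ell$ affine, and $u\in L^2(Q')$ a solution in $Q'$. The map $T:(\phi,\ell,u)\mapsto f\in H^1(Q)$ depends on neither $z$ nor $U$.

We claim that its Hilbert--Schmidt norm satisfies $\|T\|_{\rm HS}\le C\tau^{-C(d)}$. On a ball, the $i$-th singular value of $H^{d+1}\hookrightarrow H^1$ is $O(i^{-1})$, and multiplication by $g_0$ is bounded on $H^1$. This handles $\phi$, while $\ell$ ranges over a finite-dimensional space. For $u$ we iterate Caccioppoli's inequality, as in~\cite{BH}. Restricting $L^2$ solutions to a smaller concentric ball factors through $H^1\hookrightarrow L^2$, so it has singular values $O(i^{-1/d})$. A composition of $d$ such restrictions is Hilbert--Schmidt, and one more restriction maps boundedly into $H^1$. The claim follows by covering $Q\cap\{y_d<-3\tau\}$ with balls of radius $c\tau$ and scaling.

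The function $\mathcal E(s):=\|\Pi_sT\|_{\rm HS}^2$ is nondecreasing and bounded by $C\tau^{-C(d)}$. By~\eqref{e.nested} and Pythagoras' theorem,
\[
\mu_t(z)\le C\tau^{-1}\big(\mathcal E(z_d+t)-\mathcal E(z_d-t)\big)+Ct.
\]
Integrating in $z$ and summing over the balls gives $\langle\mu_t\rangle\le C\tau^{-C(d)}t$. This is at most $Ct^\alpha$ if $\delta$ is small.
\end{proof}

\begin{proposition}\label{p.stable}
For $h\in(0,c]$, define
\[
M_h(x,\theta):=\sup\big\{|F^\ep(x',\theta')-F^{h^2}(x,\theta)|:\ \ep\le h^2,\ |x'-x|\le h,\ |\theta'-\theta|\le h\big\}.
\]
Then $M_h\le Ch^\gamma$ and $\langle M_h(x,\cdot)\rangle\le Ch^\alpha$. In particular, $F^\ep$ converges uniformly to some $F\in C^{0,\gamma}(\partial\Omega\times\T^d)$. If $\gamma>\frac12$, then $|F^\ep-F|\le C\ep^{1/2}$.
\end{proposition}

\begin{proof}
Fix a unit vector $b$. Let $U_1,G,p,n$ be the objects in~\eqref{e.F} for $F^{h^2}(x,\theta)$, and let $U_2$ be the domain for $F^\ep(x',\theta')$. Write $\Psi_i:=\Psi^p_{U_i}$ and $W_2:=W^p_{U_2}$. Let $R:=c_0/h$. In $B_{4R}(\theta)$, both domains agree with $\{(y-\theta)\cdot n<0\}$ outside the set
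\begin{equation}\label{e.wedge}
\big\{y:\ |(y-\theta)\cdot n|\le Ch(1+|y-\theta|)\big\}.
\end{equation}
We take $c_0$ and $h$ so small that this set has width at most $\frac1{10}$ there. Using the same $G$ and $p$ for both domains costs $Ch$, by~\eqref{e.corr}. So does replacing $\int_{U_2}\a\nabla G\cdot p$ by $\int_{U_1}\a\nabla G\cdot p$. It remains to estimate
\[
I:=\int\a\nabla G\cdot\nabla(\Psi_2-\Psi_1).
\]

\emph{Step 1. An identity.} Let $w\in H^1_0(U_1)$ be such that $u:=G+w$ is a solution in $U_1$. The equations for $w$ and $\Psi_1$ give $\int\a\nabla G\cdot\nabla\Psi_1=\int\a\nabla w\cdot p$. Let $\kappa$ be a cutoff equal to one on $B_R(\theta)$ and supported in $B_{2R}(\theta)$. Set
\[
\tilde\Psi:=\chi^p-\kappa W_2,\qquad v:=\ell^p+\tilde\Psi .
\]
Then $\tilde\Psi=\Psi_2$ in $B_R(\theta)$. With the functions $\eta_j$ attached to $U_1$, and $\eta_0:=1-\sum_{j\ge1}\eta_j$, we obtain
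\[
I=\sum_{j\ge0}I_j,\qquad I_j:=\int\a\nabla u\cdot\nabla(\eta_j\tilde\Psi)-\int\a\nabla(\eta_jw)\cdot\nabla v .
\]

\emph{Step 2. The interior term.} The first integral in $I_0$ vanishes, since $u$ is a solution in $U_1$ and $u=0$ on the rest of the support of $\eta_0$. In the second, we may replace $v$ by $-\kappa W_2$. By~\eqref{e.wedge}, $\kappa\eta_0w$ is compactly supported in $U_2$, where $W_2$ is an adjoint solution. Only the terms containing $\nabla\kappa$ therefore survive, and
\[
|I_0|\le\frac CR\int_{B_{2R}(\theta)\setminus B_R(\theta)}\big(|\nabla(\eta_0w)||W_2|+|w||\nabla W_2|\big)\le\frac CR\le Ch.
\]
Here we used Lemma~\ref{l.decay}(i), \eqref{e.corr}, and the comparability of $d_{U_1}$ and $d_{U_2}$ in $B_{2R}(\theta)$.

\emph{Step 3. The boundary terms.} Let $r_j:=1+|z_j-\theta|$. By Lemma~\ref{l.decay}(i), the $H^1(B_4(z_j))$ norms of $u$ and $w$ are at most $Cr_j^{-d}$. Thus $|I_j|\le Cr_j^{-d}$, and the terms with $r_j\ge R/2$ sum to at most $Ch$.

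For $r_j<R/2$, let $t_j:=Chr_j$. The triple $(U_1,u,G)$ becomes $t_j$-flat at $z_j$ after dividing $u$ and $G$ by $Cr_j^{-d}$; note that $G$ can be replaced by zero when $r_j>6$. The triple $(U_2,v,\ell^p)$ becomes $t_j$-flat for $\a^*$ after subtracting $\ell^p(z_j)$ and dividing by $C$. Hence
\begin{equation}\label{e.sum}
M_h(x,\theta)\le Ch+C\sum_{r_j<R/2}r_j^{-d}\mu_{t_j}(z_j).
\end{equation}
The points $z_j-\theta$ do not depend on $\theta$, and $\sum_jr_j^{\alpha-d}\le C$. Both bounds on $M_h$ now follow from Lemma~\ref{l.local}.

If $(x',\theta')=(x,\theta)$, the two boundaries are tangent at $\theta$ and we can take $t_j=Ch^2r_j^2$. For $\gamma>\frac12$, the right side of~\eqref{e.sum} is then at most $Ch+Ch^{2\gamma}R^{2\gamma-1}\le Ch$. This gives the last assertion.
\end{proof}

We define the homogenized boundary condition by
\[
\bar g(x):=\langle F(x,\cdot)\rangle .
\]
Proposition~\ref{p.stable} implies that
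\begin{equation}\label{e.gbar}
\bar g\in C^{0,\alpha}(\partial\Omega),\qquad|\langle F^\ep(x,\cdot)\rangle-\bar g(x)|\le C\ep^{\alpha/2}.
\end{equation}

Suppose now that $\a$ is smooth. As $\ep\to0$, the domain $U$ in~\eqref{e.F} converges locally to $H=\{(y-\theta)\cdot n<0\}$. By~\eqref{e.corr} and the uniqueness in (D), $W_U^p$ converges weakly in $H^1_{\rm loc}$ to the bounded adjoint solution $W_H^p$ in $H$ with boundary values $\chi^p$. Define the matrix $\omega(n,\theta)$ by
\[
\omega(n,\theta)^Tb:=n\cdot\a^*(p+\nabla\chi^p-\nabla W_H^p)(\theta).
\]
By (D), it is smooth and periodic in $\theta$, uniformly in $n$. Passing to the limit in~\eqref{e.F} and integrating by parts, we find
\begin{equation}\label{e.omega}
F(x,\theta)=\int_{n^\perp}\vartheta(z)\,\omega(n,\theta+z)\,g(x,\theta+z)\,dz,\qquad\bar g(x)=\langle\omega(n,\cdot)g(x,\cdot)\rangle .
\end{equation}
This is the representation of $\bar g$ as a weighted average found in~\cite{AKMP}. For constant coefficients, $\omega$ is the identity.

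\section{Proofs of the main results}\label{s.proofs}

\begin{proof}[Proof of Theorem~\ref{t.1}]
Here $\gamma$ can be taken arbitrarily close to one. The regularity of $\bar g$ follows from~\eqref{e.gbar}.

\emph{Step 1. Upper bounds.} Write $F(x,\theta)=\bar g(x)+\sum_{\xi\ne0}c_\xi(x)\e(\xi\cdot\theta)$. By~\eqref{e.omega}, $\|c_\xi\|_{L^\infty}$ decays faster than any power of $|\xi|$. By Proposition~\ref{p.stable}, $\|c_\xi\|_{C^{0,\gamma}}\le C$. By interpolation, $\|c_\xi\|_{C^{0,2/3}}$ also decays faster than any power. Combining Propositions~\ref{p.reduction} and~\ref{p.stable} with Lemma~\ref{l.norm}(i) and (ii), we get, for every $N$,
\begin{equation}\label{e.master}
\|u^\ep-\bar u\|_{L^q(\Omega)}\le C\ep^{1/q}+C\sup_{\xi\ne0}|\xi|^{-N}\|\e_{\xi/\ep}\|_{*,q}.
\end{equation}
If $|\xi|=1$, then $V(\xi/\ep)\ge c\ep$. Moreover (C) gives $|E_{\xi/\ep}|\ge\frac12$ within distance $c\ep$ of $\partial\Omega$. The first term in~\eqref{e.master} is therefore dominated by the right sides of (i) and (ii). Now (i) follows from Lemma~\ref{l.norm}(i), and (ii) follows from Proposition~\ref{p.volume}.

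\emph{Step 2. Lower bound.} For $g=\e(m\xi\cdot y)b$, formula~\eqref{e.omega} gives $|\bar g|\le C/m$. By (C), we can fix $m$ so that $|\bar u|\le\frac14$. Let $x\in\partial\Omega$ and $r=r_{\xi/\ep}(x)$. By (C) and~\eqref{e.small}, for small $\tau$ and $0<t<\tau^2r$,
\[
|u^\ep(x-tn(x))-g(x/\ep)|\le Cm\tau+\frac{Ct}{\tau r}\le Cm\tau .
\]
Fix $\tau$ so that this is at most $\frac12$. Then $|u^\ep-\bar u|\ge\frac14$ at all these points, and they form a set of volume at least $cV(\xi/\ep)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.convex}]
The assumption implies $|n(x)-n(x')|\ge c|x-x'|^{k-1}$. Let $\varrho(x)$ be the distance from $x$ to the two boundary points with normals $\pm\zeta/|\zeta|$. The tangential gradient of $\zeta\cdot x$ has length at least $c|\zeta|\varrho^{k-1}$. By~\eqref{e.small}, it has length at most $C/r_\zeta$. Since $r_\zeta$ is Lipschitz, we deduce
\[
r_\zeta\le C\min\{|\zeta|^{-1/k},\ |\zeta|^{-1}\varrho^{1-k}\}.
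\]
Integration gives $V(\zeta)\le C|\zeta|^{-\min\{1,d/k\}}$, with an extra factor $\log|\zeta|$ if $k=d$. Theorem~\ref{t.1}(ii) now gives the case $q>2$.

If $k=2$, the same bound shows that $\int_{v_l^\perp}R_l^2$ is at most $C|\zeta|^{-1}$ for $d=2$, and at most $C|\zeta|^{-3/2}$ for $d\ge3$. The case $q=2$ then follows from~\eqref{e.refined} and~\eqref{e.master}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.2}]
\emph{Step 1. Upper bound.} We may assume $q>1$. Under either assumption on $\a$, we can take $\alpha$ arbitrarily close to one with $3\alpha+\gamma>3$, and Proposition~\ref{p.reduction} applies with exponent $\max\{q,2\}$. By Lemma~\ref{l.norm}(i) and~\eqref{e.gbar},
\[
\|u^\ep-\bar u\|_{L^q(\Omega)}\le C\ep^{1/\max\{q,2\}}+C\ep^{\alpha/2}+C\|F^\ep(x,x/\ep)-\langle F^\ep(x,\cdot)\rangle\|_{*,q}.
\]
Since $\frac\alpha2>\frac13\ge\frac1k$, the first two terms are consistent with~\eqref{e.typek}. By Proposition~\ref{p.stable}, the components of $F^\ep/C$ satisfy~\eqref{e.osc}. Proposition~\ref{p.ergodic} therefore bounds the last term.

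\emph{Step 2. Optimality.} Take a smooth simple closed curve in the half-plane $\{(t,x_d):t>-1\}$ which coincides with $x_d=t^k$ near the origin, and whose curvature has only simple zeros elsewhere. If $d=2$, let $\Omega$ be its interior. If $d\ge3$, let $\Omega$ be the solid of revolution obtained by setting $t=|x'|-2$. This domain is of type $k$. For the Laplacian and $g=\e(y_d)$, we have $\bar u=0$ and $u^\ep=E_{e_d/\ep}$. By Lemma~\ref{l.norm}(i), it suffices to bound $\|\e(x_d/\ep)\|_{*,q}$ from below.

Let $\eta\in C_c^\infty(-1,1)$ equal one on $[-\frac12,\frac12]$. For small $s$, set $\Phi_s:=\eta(t/s)\eta(x_d/s)$, so that $\|\Phi_s\|_{W^{1,q'}(\Omega)}\le Cs^{1-2/q}$. After dividing $\Phi_s$ by a fixed smooth Jacobian, its pairing with $\e(x_d/\ep)$ is
\[
\int_\R\e(t^k/\ep)\,\eta(t/s)\,dt=\ep^{1/k}\big(c_k+o(1)\big)\qquad\text{as }s\ep^{-1/k}\to\infty,
\]
where $c_k=\int_\R\e(t^k)\,dt\ne0$.

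For $q<2$, take $s$ fixed. The test function is then fixed and smooth, so~\eqref{e.green} covers $q=1$ as well. For $q>2$, take $s=A\ep^{1/k}$ with $A$ large. For $q=2$, sum $\Phi_s$ over dyadic $s\in[A\ep^{1/k},c]$. The gradients have disjoint supports, so the sum has $H^1$ norm at most $C|\log\ep|^{1/2}$, while its pairing has modulus at least $c\,\ep^{1/k}|\log\ep|$. In each case we obtain the reverse of~\eqref{e.typek} for small $\ep$.
\end{proof}

\end{document}
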